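\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\m{{\mathfrak m}}
\def\Sh{{\widehat S}}
\def\Hom{{\rm Hom}}
\def\MF{{\rm MF}}
\def\gr{{\rm gr}\,}
\def\ord{{\rm ord}\,}

\begin{document}
\title{Tangent Cones of Matrix Factorizations and the $g$-Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We attach a tangent cone to every matrix factorization of a complex
hypersurface singularity. It is a quasi-homogeneous matrix factorization of
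the leading part of the potential, semistable for a stability condition of
Gepner type, and it depends functorially on the given object. We prove that
its mass is upper semicontinuous along algebraic curves and drops strictly
under every relevant deformation. These are algebraic forms of the existence
of infrared fixed points and of the $g$-theorem of Affleck and Ludwig for
D-branes in Landau-Ginzburg models.
\end{abstract}
\maketitle

\section{Introduction}
This paper uses stability conditions on graded matrix factorizations to study
matrix factorizations which have no grading. The question comes from the
renormalization group flow of D-branes, and we begin by recalling it.

For a quasi-homogeneous polynomial $f_0$, Takahashi \cite{ta} defined the
category $D^b_\Z(\A_{f_0})$ of graded matrix factorizations. For $f_0=x^h$ he
found a stability condition in the sense of Bridgeland \cite{br} on which the
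grade shift acts by a rotation. Such stability conditions are now said to be of
Gepner type \cite{to}. They exist for ADE singularities \cite{kst} and, by a
recent theorem of Aravena, Liu and Tevelev \cite{alt}, for all smooth
projective hypersurfaces. Their semistable objects are expected to describe
conformal boundary conditions, and the mass of such an object is its boundary
entropy $g$ up to a common factor (see \cite{hkms}).

Over an ADE singularity every matrix factorization can be graded. In general
there is an obstruction \cite{hw,wa}, and the potential itself need not be
quasi-homogeneous. A matrix factorization without a grading has neither a phase
nor a mass. It is expected to flow to a conformal boundary condition (see
\cite{wa,bro}), and according to Affleck and Ludwig \cite{al} the number $g$
should decrease under relevant perturbations. A physical derivation of the last
statement is given in \cite{fk}. Thus one is led to the following problem.

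\begin{prob}\label{prob}
Construct, from an arbitrary matrix factorization $E$, a semistable graded
matrix factorization which is the infrared limit of $E$. Show that it is
unique, and that its mass decreases under relevant deformations of $E$.
\end{prob}

We solve this problem. Let $f\in\C[[x_1,\dots,x_n]]$ be any nonzero power
series of multiplicity at least two, and fix a stability condition of Gepner
type for its leading form $f_0$. One always exists (Proposition
\ref{prop:exist}). We show that every matrix factorization $E$ of $f$ is
homotopy equivalent to one of the shape
$$
Q=\overline Q+(\text{terms of charge}>1),
$$
where $\overline Q$ is a matrix factorization of $f_0$ of charge $1$ which is
semistable of phase $0$. The object $TE$ defined by $\overline Q$ is unique and
functorial in $E$, and it has the least mass among all leading terms of $E$
(Theorem \ref{thm:cone}). We call it the tangent cone of $E$. In particular,
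every morphism of matrix factorizations acquires an R-charge. If $f_0$ has an
isolated singularity, these charges satisfy the unitarity bound
$0\le q\le\hat c$ (Corollary \ref{cor:unitary}).

Next, we define $g(E)$ to be the mass of $TE$. In a family over an algebraic
curve, $g$ takes its minimum at all but finitely many points. It is strictly
larger at each point where the deformation has R-charge less than $1$, and we
determine exactly when it jumps (Theorem \ref{thm:g}).

The closest earlier result is the construction by Chen and Sun \cite{cs} of
algebraic tangent cones of reflexive sheaves by slope stability, extended to
valuations by Hada \cite{ha}. As in their work, our existence proof is a form
of Langton's algorithm \cite{la}; see \cite{ap} for its use in derived
categories. With Gepner stability in place of slope stability, the limit is
again a matrix factorization, and its mass is subadditive on exact triangles.
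The $g$-theorem rests on this subadditivity. The triangle inequality for the
mass of graded objects is due to Ikeda \cite{ik}; see also \cite{hlr}.

Our results have two limits. They are algebraic: we construct no analytic flow
and no conformal field theory, and the physical terms serve only as a
dictionary. Also, although we allow arbitrary weights for the variables, for
unequal weights the existence of a stability condition of Gepner type is a
hypothesis.

\section{$\R$-graded and filtered matrix factorizations}
We first fix the notation and collect what we need about stability conditions.

Let $a_1,\dots,a_n$ and $h$ be positive integers and put $\theta:=2/h$. Put
$S:=\C[x_1,\dots,x_n]$ and $\Sh:=\C[[x_1,\dots,x_n]]$, and let $\m$ be the
ideal generated by the variables. We give $x_i$ the charge $\theta a_i$.
Throughout the paper
$$
f=f_0+(\text{terms of charge}>2)\in\m^2\subset\Sh,
$$
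where $f_0\ne0$ is homogeneous of charge $2$. Every nonzero $f\in\m^2$ has this
form if we take all $a_i=1$ and let $h$ be the multiplicity of $f$.

A matrix factorization of $f$ is a pair $(V,Q)$, where $V$ is a finite
dimensional $\Z_2$-graded vector space and $Q$ is an odd endomorphism of
$V\otimes\Sh$ with $Q^2=f$. Maps from $(V,Q)$ to $(V',Q')$ form a complex with
the differential $du:=Q'u-(-1)^{|u|}uQ$. We write $\MF(f)$ for the homotopy
category. Taking the cokernel of $Q:V_-\otimes\Sh\to V_+\otimes\Sh$ identifies
it with the stable category of maximal Cohen-Macaulay modules over
$R:=\Sh/(f)$, and with the quotient of $D^b({\rm mod-}R)$ by the perfect
complexes \cite{ei,or}.

A \emph{charged space} is a finite dimensional vector space graded by
$\R\times\Z_2$. We call the two degrees the charge and the parity. If $V$ and
$V'$ are charged spaces, a map $u:V\otimes\Sh\to V'\otimes\Sh$ is a convergent
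sum $\sum_q u_q$, where $u_q$ is a polynomial matrix which raises the charge by
$q$. For fixed $V$ and $V'$, only finitely many $q$ below a given bound can
occur. We put $\ord u:=\min\{q~|~u_q\ne0\}$.

\begin{defn}
Let $V$ be a charged space.
\begin{enumerate}
\item An $\R$-graded factorization is a pair $(V,\overline Q)$, where
$\overline Q$ is an odd endomorphism of $V\otimes S$ of charge $1$ and
$\overline Q^2=f_0$.
\item A filtered factorization is a matrix factorization $X=(V,Q)$ of $f$ with
$\ord Q\ge1$. The component $\overline Q$ of $Q$ of charge $1$ defines an
$\R$-graded factorization $\gr X:=(V,\overline Q)$.
\item A model of $E\in\MF(f)$ is a filtered factorization which is isomorphic
to $E$ in $\MF(f)$.
\end{enumerate}
These objects are called integral if the even charges of $V$ lie in $\theta\Z$
and the odd charges lie in $1+\theta\Z$.
\end{defn}

For $\R$-graded factorizations $A$ and $B$ we denote the differential on maps
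by $\overline d$, and its cohomology of charge $q$ by
$\Hom^q(A,B)=\Hom^q_+\oplus\Hom^q_-$. The spaces $\Hom^0_+$ are the morphisms
of a triangulated category $\D_\R$. The translation $A\{s\}$, $s\in\R$,
subtracts $s$ from all charges. The shift $A[1]$ subtracts $1$, reverses the
parity and changes the sign of $\overline Q$. Hence
\begin{equation}\label{eq:hom}
\Hom^q_+(A,B)=\Hom(A,B\{q\}),\quad \Hom^q_-(A,B)=\Hom(A,B[1]\{q-1\}).
\end{equation}
The integral objects form the category $\D=\D(f_0):=D^b_\Z(\A_{f_0})$ of
\cite{ta}. Since $\overline Q$ and the morphisms preserve the class of
$(\text{charge}-\text{parity})$ modulo $\theta$, the category $\D_\R$ is the
direct sum of the categories $\D\{s\}$, $0\le s<\theta$.

A factorization is called reduced if its entries lie in $\m$. Every
$\R$-graded factorization is a direct sum of a reduced one and of translates of
the trivial factorizations $(1,f_0)$ and $(f_0,1)$. By Nakayama's lemma, a
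homotopy equivalence between reduced ones is an invertible matrix.

\begin{lem}\label{lem:normal}
Let $X$ be a model of $E$. Suppose that $\gr X$ has a filtration in $\D_\R$
with factors $A_1,\dots,A_r$, where $A_1$ is the subobject. Then $E$ has a
model $X'=(V_1\oplus\dots\oplus V_r,Q)$ such that $\gr X'\simeq\gr X$, the
block $V_j\to V_i$ of $\overline Q$ vanishes for $i>j$, and the $i$-th diagonal
block is isomorphic to $A_i$. If $X$ and the $A_i$ are integral, so is $X'$.
\end{lem}
\begin{proof}
Iterated mapping cones give a block triangular factorization $A\simeq\gr X$.
By the preceding remarks, there are sums $N$, $N'$ of trivial factorizations
and an invertible matrix of charge $0$ which identifies $\gr X\oplus N'$ with
$A\oplus N$. Lift $N'$ by replacing $f_0$ with $f$, add it to $X$, and
conjugate by this matrix. We include $N$ in the first block.
\end{proof}

\begin{defn}[\cite{to}]
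A stability condition $\sigma=(Z,P)$ on $\D$ is of Gepner type if
$$
P(\phi)\{\theta\}=P(\phi+\theta),\quad
Z(A\{\theta\})=e^{\pi\sqrt{-1}\theta}Z(A).
$$
We always require the support property with respect to a lattice of finite
rank.
\end{defn}

Such a $\sigma$ extends to $\D_\R$: the functor $\{s\}$ adds $s$ to phases and
multiplies $Z$ by $e^{\pi\sqrt{-1}s}$. We write $A_\phi\in P(\phi)$ for the
Harder-Narasimhan factor of $A$ of phase $\phi$, which is functorial in $A$.
The mass of $A$ is $m(A):=\sum_\phi|Z(A_\phi)|$. By the support property, each
$P(\phi)$ is an abelian category of finite length, and
\begin{equation}\label{eq:discrete}
m\text{ takes only finitely many values below any given bound.}
\end{equation}
By the \emph{constituents} of $A$ we mean the Jordan-H\"older factors of
$\bigoplus_\phi A_\phi\{-\phi\}\in P(0)$, counted with multiplicity.

We use the following theorem of \cite{alt}: \emph{if all $a_i=1$,
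$n\ge h\ge2$ and $f_0$ defines a smooth projective hypersurface, then
$\D(f_0)$ has a stability condition of Gepner type.} The leading form of a
general $f$ is singular, so we need a supplement. The idea of inducing
stability conditions from a larger space is taken from \cite{po,alt}.

\begin{prop}\label{prop:exist}
If all $a_i=1$, then $\D(f_0)$ has a stability condition of Gepner type for
every nonzero form $f_0$ of degree $h\ge2$.
\end{prop}
\begin{proof}
Write $f_0$ as a sum of $h$-th powers of linear forms. After adding pairs of
terms which cancel, we may assume that there are at least $h$ of them and that
they span all linear forms. Then $f_0$ is the restriction to a linear subspace
of a Fermat polynomial to which \cite{alt} applies. So it suffices to pass from
a form $F=f_0+yG\in S[y]$, for which a stability condition $(Z,P)$ of Gepner
type is given, to $f_0$.

Let $i^*:\D(F)\to\D(f_0)$ be the restriction to $y=0$. It has the right adjoint
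$$
i_*(V,\overline Q):=\left(V\oplus V\{-\theta\}[1],
\begin{pmatrix}\overline Q&y\\G&-\overline Q\end{pmatrix}\right),
$$
and the unit and the counit fit into the usual exact triangles
$$
A\to i_*i^*A\to A\{-\theta\}[1],\qquad
C\{-\theta\}[1]\to i^*i_*C\to C.
$$
The functor $i_*$ preserves reduced factorizations, so it kills no nonzero
object. Declare $C$ to be semistable of phase $\phi$ if $i_*C\in P(\phi)$, and
use the central charge $Z\circ i_*$. The Gepner property and the support
property are inherited. Two axioms remain to be checked.

Suppose that $i_*C\in P(>c)$ and $i_*C'\in P(\le c)$. By adjunction,
$\Hom(i^*i_*C,C')=0$. Hence $\Hom(C\{2-\theta\},C')\to\Hom(C,C')$ is
surjective. The same argument applies to $C\{k(2-\theta)\}$ for each $k\ge0$,
and for large $k$ there is no nonzero map of charge $0$ from this object to
$C'$. Therefore $\Hom(C,C')=0$.

Next, let $A\to i_*C\to B$ be the triangle with $A\in P(>c)$ and
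$B\in P(\le c)$. We show that it is the image of a triangle in $\D(f_0)$. This
gives Harder-Narasimhan filtrations, by induction on their length. Let $C_1$ be
the cone of $i^*A\to C$. The octahedral axiom gives a triangle
$A\{-\theta\}[1]\to B\to i_*C_1$, whose first map is zero since $\theta\le1$.
Repeating this, we obtain maps $C\to C_k$ such that
\begin{equation}\label{eq:gap}
i_*C_k\simeq B\oplus A\{k(2-\theta)\},
\end{equation}
and such that $i_*C\to i_*C_k$ is an isomorphism on the parts of phase $\le c$.
Take $A$, $B$ and $C_k$ reduced, so that \eqref{eq:gap} is given by an
invertible matrix. For large $k$ there is an $r$ such that the generators of
$B$ have charges $>r+2$ and those of $A\{k(2-\theta)\}$ have charges $<r-2$.
Then no generator of $C_k$ has charge in $[r-2,r+2]$. Hence those of charge
$<r$ span a subfactorization $C'_k$, and $i_*C'_k$ is the second summand in
\eqref{eq:gap}. So $i_*$ sends $C\to C_k/C'_k$ to $i_*C\to B$.
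\end{proof}

From now on we fix a stability condition $\sigma$ of Gepner type on $\D$. The
inequality in the next lemma is \cite[Proposition 3.3]{ik}. We give a proof
because we need the case of equality.

\begin{lem}\label{lem:mass}
Let $A\to C\to B\stackrel{\delta}{\to}A[1]$ be an exact triangle in $\D_\R$.
Then $m(C)\le m(A)+m(B)$. If equality holds, then
$0\to A_\phi\to C_\phi\to B_\phi\to0$ is exact for every $\phi$. In particular,
the inequality is strict if $A\in P(0)$, $B\in P(\phi)$, $\phi>0$ and
$\delta\ne0$.
\end{lem}
\begin{proof}
For $\psi\in\R$, let $H^j_\psi$ be the cohomology with respect to the heart
$P((\psi,\psi+1])$. The function
$\lambda_\psi:={\rm Im}(e^{-\pi\sqrt{-1}\psi}Z)$ is additive and nonnegative on
this heart. Put
$$
w_\psi(C):=\sum_j\lambda_\psi(H^j_\psi C)
=\sum_\phi|Z(C_\phi)|\cdot|\sin\pi(\phi-\psi)|.
$$
This is continuous and of period $1$ in $\psi$, and its integral over $[0,1]$
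is $2m(C)/\pi$. The long exact sequence gives
$$
w_\psi(A)+w_\psi(B)-w_\psi(C)=2\sum_j\lambda_\psi({\rm Im}\,H^j_\psi\delta)\ge0,
$$
which proves the inequality.

Suppose that equality holds. Then the last expression vanishes for all $\psi$.
Call $\psi$ generic if it is not congruent modulo $\Z$ to a phase of a factor
of $A$, $B$ or $C$. For such $\psi$, the function $\lambda_\psi$ is positive on
nonzero subobjects of $H^j_\psi A$. Hence all $H^j_\psi\delta$ vanish, and
$$
0\to H^0_\psi A\to H^0_\psi C\to H^0_\psi B\to0
$$
is exact. Take a generic $\psi$ slightly smaller than $\phi$ and apply
$\Hom(-,N)$ for $N\in P(\phi)$. We see that $A_\phi\to C_\phi\to B_\phi\to0$ is
exact. Take a generic $\psi$ slightly larger than $\phi-1$ and apply
$\Hom(N,-)$. We see that $A_\phi\to C_\phi$ is injective.

In the situation of the last assertion, $C$ has no factor of phase $>\phi$.
Equality would make $C_\phi\to C\to B$ an isomorphism, and then $\delta=0$.
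\end{proof}

\section{Tangent cones of objects of $\MF(f)$}
We call a filtered factorization $X$ \emph{pure} if $\gr X\in P(0)$. Our first
main result is the following.

\begin{thm}\label{thm:cone}
\begin{enumerate}
\item Every $E\in\MF(f)$ has a pure model $X$.
\item A morphism in $\MF(f)$ between pure factorizations has a representative
$u$ with $\ord u\ge0$, and the class of $u_0$ depends only on the morphism.
Hence $TE:=\gr X$ defines an additive functor
$$
T:\MF(f)\to P(0)\subset\D_\R,
$$
which is independent of the choice of pure models up to isomorphism.
\item For every model $X'$ of $E$ we have $m(TE)\le m(\gr X')$. Equality holds
if and only if $\gr X'$ and $TE$ have the same constituents.
\end{enumerate}
\end{thm}

\begin{rem}
Let $M$ be a maximal Cohen-Macaulay $R$-module. Its associated graded module
for the $\m$-adic filtration is in general not Cohen-Macaulay. The theorem says
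that, up to free summands, $M$ has an $\R$-filtration whose associated graded
module is maximal Cohen-Macaulay over $S/(f_0)$ and semistable of phase $0$,
and that this module is unique up to free summands.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We first show that models exist.

\begin{lem}\label{lem:model}
Every $E\in\MF(f)$ has a model.
\end{lem}
\begin{proof}
Let $M$ be the cokernel module of $E$. Filter $\Sh$ by the weighted order, so
that $x_i\in F^{a_i}$ and $f\in F^h$, and put $F^jM:=(F^j\Sh)M$. Since $\Sh$ is
complete, a finite graded free resolution of the associated graded module lifts
to a filtered free resolution $(L,s_0)\to M$ over $\Sh$ which is exact on each
$F^j$. Then $F^j\Hom(L,L)$ is quasi-isomorphic to $F^j\Hom(L,M)$. So it has no
homology in positive homological degrees, and its homology in degree $0$ embeds
in $\Hom(M,M)$.

As $fM=0$, we can therefore choose inductively maps $s_k\in F^{kh}\Hom(L,L)$ of
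homological degree $2k-1$ such that
$$
s_0s_1+s_1s_0=f,\qquad\sum_{i+j=k}s_is_j=0\quad(k\ge2).
$$
These are the higher homotopies of \cite[Theorem 7.1]{ei}, and $Q:=\sum_ks_k$
satisfies $Q^2=f$. By \cite[Theorem 7.2]{ei}, the reduction of $Q$ modulo $f$
is the periodic tail of a free resolution of $M$ over $R$. Since even syzygies
of $M$ are stably isomorphic to $M$, we have $(L,Q)\simeq E$.

Give a generator of $L_i$ of filtration degree $j$ the charge $\theta j-i$.
Then $\ord s_k\ge\theta kh-(2k-1)=1$.
\end{proof}

Now we start from an arbitrary model $(V,Q)$ and change its charges in three
steps. If $V=\bigoplus_iV_i$ and each $V_i$ is replaced by $V_i\{\rho_i\}$,
then a component of $Q$ from $V_j$ to $V_i$ of charge $q$ gets the charge
\begin{equation}\label{eq:move}
q-\rho_i+\rho_j.
\end{equation}

\smallskip\noindent
{\it Step 1. We make the model integral.}
Write $V=\bigoplus_iV_i$ so that $V_i\{\rho_i\}$ is integral, where the
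$\rho_i\in[0,\theta)$ are distinct. The old $\overline Q$ is block diagonal. For
$q\ge1$, the number \eqref{eq:move} lies in $1+\theta\Z$ and exceeds
$1-\theta$. So it is at least $1$, and it can equal $1$ only if
$\rho_i\ge\rho_j$. Thus we obtain an integral model whose leading term is block
triangular. Its diagonal blocks are translates of the old ones.

\smallskip\noindent
{\it Step 2. We bring the phases into $(-\theta,0]$.}
Let $X$ be integral. After a translation by a multiple of $\theta$, all phases
of $\gr X$ are $\le0$. Consider the triangle
$$
A\to\gr X\to B,\qquad A\in P((-\theta,0]),\quad B\in P(\le-\theta).
$$
By Lemma \ref{lem:normal} we may assume that $V=V_A\oplus V_B$ and that
$\overline Q$ has no block $V_A\to V_B$. By integrality, this block of $Q$ has
order $\ge1+\theta$. Replace $V_B$ by $V_B\{\theta\}$. Now the block
$V_A\to V_B$ has order $\ge1$ and the block $V_B\to V_A$ has order
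$\ge1+\theta$. We obtain an integral model $X^+$ with an exact triangle
$$
B\{\theta\}\to\gr X^+\to A.
$$
The phases of $\gr X^+$ are still $\le0$. The least of them either exceeds
$-\theta$, or exceeds the least phase of $\gr X$ by at least $\theta$. Hence
after finitely many repetitions all phases lie in $(-\theta,0]$.

\smallskip\noindent
{\it Step 3. We make the phases equal.}
Let $A_1,\dots,A_r$ be the Harder-Narasimhan factors of $\gr X$, with phases
$0\ge\phi_1>\dots>\phi_r>-\theta$. Apply Lemma \ref{lem:normal} and put
$\rho_i:=-\phi_i$. For $i<j$ we have $q\ge1$ and $\rho_j>\rho_i$ in
\eqref{eq:move}. For $i>j$ we have $q\ge1+\theta$ and $\rho_i-\rho_j<\theta$.
So all blocks off the diagonal get order $>1$. The new leading term is
$\bigoplus_iA_i\{-\phi_i\}\in P(0)$. This proves (1).

\smallskip
For (2) we use the following lemma.

\begin{lem}\label{lem:order}
Let $X$ and $Y$ be filtered factorizations, and let $\kappa$ be a nonzero
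homotopy class of even or of odd closed maps from $X$ to $Y$. Then $\kappa$ has
a representative $u$ of maximal order $q$, and the class of $u_q$ in
$\Hom^q(\gr X,\gr Y)$ is not zero.
\end{lem}
\begin{proof}
The boundaries form a submodule of a finitely generated $\Sh$-module, so they
are closed in the $\m$-adic topology. Hence the orders of the representatives
of $\kappa$ are bounded, and the maximum is attained. Clearly
$\overline du_q=0$. If $u_q=\overline dw$ with $w$ of charge $q-1$, then $u-dw$
has order $>q$, a contradiction.
\end{proof}

Let $X$ and $Y$ be pure. By \eqref{eq:hom} and semistability,
\begin{equation}\label{eq:neg}
\Hom^q(\gr X,\gr Y)=0\quad\text{for }q<0.
\end{equation}
By Lemma \ref{lem:order}, every morphism has a representative $u$ of order
$\ge0$. Suppose that $u=dw$, and let $p:=\ord w$. If $p<-1$, then
$\overline dw_p=0$. By \eqref{eq:neg} we can then raise the order of $w$ by
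subtracting a boundary. After finitely many such changes $\ord w\ge-1$, and
$u_0=\overline dw_{-1}$. So the class of $u_0$ is well defined. It is compatible
with composition, and (2) follows.

Finally, apply Steps 1--3 to $X'$. At each move the new leading term has a
filtration with the following property: the constituents of its factors, taken
together, are the constituents of the old leading term. By Lemma
\ref{lem:mass}, the mass does not increase, and if it stays the same then so do
the constituents. By (2), the last leading term is $TE$. Conversely, the
constituents determine the mass. This proves (3).
\end{proof}

\begin{defn}
We call $TE$ the tangent cone of $E$. For a nonzero even or odd morphism
$\kappa$ between objects of $\MF(f)$, its R-charge $q(\kappa)$ is the maximal
order of a representative with respect to pure models. We put $q(0):=\infty$.
An odd morphism $\kappa$ is called relevant if $q(\kappa)<1$.
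\end{defn}

Clearly $q(\kappa\kappa')\ge q(\kappa)+q(\kappa')$. An isomorphism between two
pure models and its inverse both have R-charge $\ge0$, so $q(\kappa)$ does not
depend on the models. By Lemma \ref{lem:order} applied to the identity, $TE=0$
only if $E=0$.

\begin{cor}\label{cor:unitary}
Suppose that $f_0$ has an isolated singularity, and put
$\hat c:=\sum_i(1-\theta a_i)$. Then every nonzero even or odd morphism
satisfies
$$
0\le q(\kappa)\le\hat c.
$$
In particular, every element of $\Sh$ of order $>\hat c$ annihilates all
morphisms in $\MF(f)$.
\end{cor}
\begin{proof}
By Serre duality, $\Hom^q(A,B)$ is dual to $\Hom^{\hat c-q}(B,A)$. Indeed, the
Kapustin-Li pairing has charge $\hat c$ and is nondegenerate \cite{mu}. Now use
\eqref{eq:neg} and Lemma \ref{lem:order}.
\end{proof}

For an ordinary singularity of multiplicity $h$, this says that $\m^k$
annihilates $\MF(f)$ as soon as $k>n(h-2)/2$. The Jacobian ideal contains
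$\m^k$ only for $k>n(h-2)$.

\section{The $g$-theorem on $\MF(f)$}
We now study how the mass of the tangent cone changes in triangles and in
families.

\begin{defn}
For $E\in\MF(f)$ we put $g(E):=m(TE)=Z(TE)$.
\end{defn}

The function $g$ is additive on direct sums and positive on nonzero objects. If
$X$ is a pure model of $E$, then $X[1]\{-1\}$ is a pure model of $E[1]$. Hence
$g(E[1])=g(E)$.

\begin{prop}\label{prop:triangle}
Let $E'\to E\to E''\to E'[1]$ be an exact triangle in $\MF(f)$, and regard its
last map as an odd morphism $\kappa$ from $E''$ to $E'$. Then
$$
g(E)\le g(E')+g(E''),
$$
and the inequality is strict if and only if $\kappa$ is relevant.
\end{prop}
\begin{proof}
Take pure models $(V',Q')$ and $(V'',Q'')$, and a representative $u$ of
$\kappa$ of order $q:=q(\kappa)$. Then
$$
E\simeq X:=\left(V'\oplus V'',
\begin{pmatrix}Q'&u\\0&Q''\end{pmatrix}\right).
$$
If $q\ge1$, then $X$ is filtered and $\gr X$ is an extension of $TE''$ by
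$TE'$. So $X$ is pure, and equality holds.

If $q<1$, replace $V''$ by $V''\{1-q\}$. Then $X$ is filtered, and there is an
exact triangle
$$
TE'\to\gr X\to TE''\{1-q\}\stackrel{u_q}{\longrightarrow}TE'[1].
$$
Its last map is not zero by Lemma \ref{lem:order}, and its third term is
semistable of phase $1-q>0$. Theorem \ref{thm:cone} (3) and Lemma
\ref{lem:mass} give $g(E)\le m(\gr X)<g(E')+g(E'')$.
\end{proof}

Let $C$ be a smooth connected affine curve over $\C$. A \emph{family} over $C$
is an odd matrix $Q$ with entries in $\O(C)\otimes_\C\Sh$ such that $Q^2=f$.
For an effective divisor $D$ on $C$, reduction of $Q$ gives an object
$$
E_D:=(V\otimes H^0(\O_D),Q)\in\MF(f).
$$
For a point $b\in C$ and $N\ge1$, there is an exact triangle
\begin{equation}\label{eq:ks}
E_{Nb}\to E_{(N+1)b}\to E_b\stackrel{\kappa_N}{\longrightarrow}E_{Nb}[1].
\end{equation}
The class $\kappa_1$ is the Kodaira-Spencer class, represented by the
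derivative of $Q$ at $b$. Our second main result is the following.

\begin{thm}\label{thm:g}
For every family over $C$ there is a number $g_*$ with the following
properties.
\begin{enumerate}
\item $g(E_b)\ge g_*$ for all $b\in C$, with equality for all but finitely
many $b$.
\item For each $b\in C$ we have
$$
g_*=\lim_{N\to\infty}\frac{g(E_{Nb})}{N}=\inf_{N\ge1}\frac{g(E_{Nb})}{N}.
$$
\item $g(E_b)>g_*$ if and only if one of the classes $\kappa_N$ at $b$ is
relevant. In particular, $g$ drops strictly under every deformation whose
Kodaira-Spencer class is relevant.
\end{enumerate}
\end{thm}
\begin{proof}
We compare a thick point with a linearly equivalent set of distinct points.

Regard $g$ as a function on $D^b({\rm mod-}R)$ through the quotient functor to
$\MF(f)$. Let $\overline C$ be the smooth compactification of $C$ and let
$\gamma$ be its genus. The cokernel module of the family is a coherent sheaf on
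$C\times{\rm Spec}\,R$. Extend it to a coherent sheaf $\M$ on
$\overline C\times{\rm Spec}\,R$, which is projective over $R$. For an
effective divisor $D$ on $\overline C$, put
$$
g(D):=g\bigl({\bf R}\Gamma(\M\otimes^{\bf L}\O_D)\bigr),\qquad
c:=2g({\bf R}\Gamma(\M)).
$$
The function $g(D)$ is nonnegative, and additive for divisors with disjoint
supports. If $D$ is supported in $C$, then $g(D)=g(E_D)$. Indeed, the two-term
free resolution of $\M$ over $C$ stays exact modulo $D$, because $f$ remains a
nonzerodivisor.

There is an exact triangle
$$
{\bf R}\Gamma(\M)\to{\bf R}\Gamma(\M\otimes\O(D))\to
{\bf R}\Gamma(\M\otimes^{\bf L}\O_D),
$$
whose middle term depends only on the linear equivalence class of $D$. So
Proposition \ref{prop:triangle} gives
\begin{equation}\label{eq:linear}
|g(D)-g(D')|\le c\quad\text{if }D\sim D'.
\end{equation}
The constant $c$ does not depend on the degree of $D$.

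Fix $b\in C$. The sequence $g(Nb)$ is subadditive by Proposition
\ref{prop:triangle}. Hence $g(Nb)/N$ converges to its infimum. Let
$b_1,\dots,b_N$ be distinct points of $C$. The divisor
$(N+2\gamma)b-\sum_ib_i$ has degree $2\gamma$, so its linear system has no base
point. It therefore contains an effective divisor which avoids all $b_i$. By
\eqref{eq:linear},
\begin{equation}\label{eq:key}
\sum_{i=1}^Ng(E_{b_i})\le g\bigl((N+2\gamma)b\bigr)+c
\le(N+2\gamma)\,g(E_b)+c.
\end{equation}

By \eqref{eq:discrete}, the function $b\mapsto g(E_b)$ has a minimum $g_*$, and
its other values are at least $g_*+\varepsilon$ for some $\varepsilon>0$. Take
$b$ with $g(E_b)=g_*$ in \eqref{eq:key}. We see that at most
$(2\gamma g_*+c)/\varepsilon$ points have a value different from $g_*$. This
proves (1).

For arbitrary $b$, the first inequality in \eqref{eq:key} gives
$\lim g(Nb)/N\ge g_*$. For $N>2\gamma$ the divisor $Nb$ is very ample. So it is
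linearly equivalent to a sum of $N$ distinct points of $C$ at which the value
is $g_*$. Then \eqref{eq:linear} gives $g(Nb)\le Ng_*+c$. This proves (2).

By (2) and subadditivity, $g(E_b)=g_*$ if and only if $g(E_{Nb})=Ng(E_b)$ for
all $N$. By Proposition \ref{prop:triangle} applied to \eqref{eq:ks}, this
holds if and only if no $\kappa_N$ is relevant. This proves (3).
\end{proof}

The usual formulation compares a conformal boundary condition with the end
point of the flow started by a relevant perturbation. In this case there are no
exceptional values of the coupling constant.

\begin{cor}
Let $f=f_0$, and let $A=(V,\overline Q)\in\D$ be semistable. Let $E=(V,Q)$ be a
matrix factorization of $f$ with
$$
Q=\overline Q+\sum_{j\ge k}u^{(j)},\qquad k\ge1,
$$
where $u^{(j)}$ has charge $1-j\theta$. Then $g(E)\le|Z(A)|$. The inequality is
strict if the class of $u^{(k)}$ in $\Hom^{1-k\theta}(A,A)$ is not zero.
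\end{cor}
\begin{proof}
The sum is finite, and $Q(s):=\overline Q+\sum_js^ju^{(j)}$ is a family over
the affine line with $g(E_0)=|Z(A)|$. For $z\in\C$, the operation
$$
Q(x_1,\dots,x_n)\mapsto e^{-z}Q(e^{z\theta a_1}x_1,\dots,e^{z\theta a_n}x_n)
$$
is an autoequivalence of $\MF(f)$. On a charged space, up to conjugation by a
diagonal matrix, it multiplies the component of charge $q$ by $e^{z(q-1)}$.
Hence it preserves pure models and their leading terms, and so it preserves
$g$. It also sends $E=E_1$ to $E_s$, where $s=e^{-z\theta}$. Therefore
$g(E)=g_*\le g(E_0)$.

Since $Q(s)\equiv\overline Q$ modulo $s^k$, the target of the class $\kappa_k$
at $s=0$ is a sum of $k$ copies of $E_0$. One component of $\kappa_k$ is
$u^{(k)}$. If its class is not zero, it has R-charge $1-k\theta<1$, because the
differential of $E_0$ is homogeneous. Now apply Theorem \ref{thm:g} (3).
\end{proof}

\begin{exmp}
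Let $f=x^h$, with the stability condition of \cite{ta}. The factorization
$(x^l,x^{h-l})$ is semistable for each grading, and its mass is
$2\sin(l\pi/h)$. For $l,l'\ge1$ with $l+l'\le h$, consider the family
$$
\begin{pmatrix}x^l&s\\0&x^{l'}\end{pmatrix}
\begin{pmatrix}x^{h-l}&-sx^{h-l-l'}\\0&x^{h-l'}\end{pmatrix}=x^h.
$$
For $s\ne0$ the fiber is isomorphic to $(x^{l+l'},x^{h-l-l'})$. Theorem
\ref{thm:g} becomes
$$
\sin\frac{(l+l')\pi}{h}<\sin\frac{l\pi}{h}+\sin\frac{l'\pi}{h},
$$
the triangle inequality for the chords of a regular $h$-gon.
\end{exmp}

By \eqref{eq:discrete} and Theorem \ref{thm:g}, if one repeatedly passes to the
general member of a relevant deformation, the process stops after a number of
steps bounded in terms of the initial value of $g$.

\end{document}
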